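\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\htop}{h_{\rm top}}
\newcommand{\ov}{\overline}
\newcommand{\proo}{\noindent{\it Proof.--} }
\newcommand{\fin}{\hfill$\square$\medskip}

\newtheorem{defi}{Definition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{theo}{Theorem}[section]

\begin{document}

\title{Exponential growth and density of wave fronts:\\ surfaces with generic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

On a Riemannian surface, the wave front $S_t(A)$ is the curve formed by the endpoints of the geodesics of length $t$ issued from a source $A$. In \cite{CdV-21}, which follows the study of the Euclidean disk in \cite{Co-Vi-20}, Colin de Verdi\`ere shows that its length $|S_t(A)|$ is asymptotically linear in $t$ for integrable flows, under some non-degeneracy assumptions. He contrasts this with the exponential asymptotics found by Margulis \cite{Ma-69} in negative curvature, and points out that the case of a generic metric is open. Kang and Knill \cite[Conjecture 1]{Ka-Kn-25} conjecture that, for a generic metric, the wave front of every source becomes dense.

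We treat both questions on all closed surfaces. When the Euler characteristic is negative, exponential growth is forced by the fundamental group. The difficult case is the sphere. There, the topological entropy is generically positive \cite{Co-Pa-02,Kn-We-02,Co-Ol-22}. This gives exponential growth on average (Ma\~n\'e \cite{Mn-97}) and for some open set of sources (Burns and Paternain \cite{Bu-Pa-97}), but it does not control a given source. Indeed, \cite{Bu-Pa-97} contains a sphere of positive entropy with a periodic wave front. It also contains an open set of metrics for which invariant tori keep all the geodesics leaving some region away from the set which carries the entropy.

We show that there is generically one hyperbolic closed geodesic whose stable manifold projects onto the {\it whole} surface (section \ref{sec:ubi}). On the sphere, it comes from {\it time reversal}. Consider a minimal closed invariant set which separates each unit vector $v$ from $-v$. If this set contained no closed orbit, it would look like an invariant torus with irrational slope, whereas the symmetry $v\mapsto -v$ forces the slope to be rational. The proof relies on the Birkhoff sections of Contreras and Mazzucchelli and on the homoclinic orbits of Contreras and Oliveira (section \ref{sec:gen}). It also uses theorems of Koropecki and of Franks and Le Calvez on invariant continua (Appendix \ref{app:ann}).

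In short, Theorem \ref{theo:main} says the following.

{\bf On any closed surface, for an open and dense set of smooth metrics, the wave front of every source has exponentially growing length in every open set. In particular it becomes dense. Any two points are joined by exponentially many geodesics. For a residual set of metrics and for every source $A$, the limit of $t^{-1}\log|S_t(A)|$ exists, and it is the entropy of the closure of the orbits which pass over $A$.}

We obtain the exponential rate, not an equivalent $ce^{ht}$ as in Margulis' theorem. The conjecture of Kang and Knill also concerns higher dimensions and manifolds with boundary, which we do not consider.

\section{Wave fronts}

Let $(X,g)$ be a smooth closed connected Riemannian surface. We write $\Sigma$ for its unit tangent bundle, $\pi_X:\Sigma\to X$ for the projection, $\Sigma^A$ for the fibre over $A$ and $\phi_t$ for the geodesic flow. Thus $S_t(A)=\pi_X(\phi_t(\Sigma^A))$. As in \cite{CdV-21}, lengths are counted with multiplicity: for an open set $D\subset X$,
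\[ |S_t(A)\cap D|=\int_{\{\omega\in\Sigma^A\,|\,\pi_X\phi_t(\omega)\in D\}}\Big\|\frac{d}{d\omega}\pi_X\phi_t(\omega)\Big\|\,|d\omega| , \]
and $|S_t(A)|$ corresponds to $D=X$. We put $K_A:=\ov{\phi_\R(\Sigma^A)}$.

The flow $\phi_t$ is the Reeb flow of the Liouville form $\lambda$. The fibres $\Sigma^A$ and all strong stable or unstable curves are tangent to $\ker\lambda$. The {\it flip} $\iota(v)=-v$ is a free involution which satisfies
\[ \iota\circ\phi_t=\phi_{-t}\circ\iota,\qquad \iota^\star\lambda=-\lambda . \]
It preserves $\lambda\wedge d\lambda$, hence the orientation of $\Sigma$. No orbit is its own flip, since $\iota v=\phi_tv$ would make $\phi_{t/2}v$ a fixed point of $\iota$. A set is called {\it invariant} if the flow preserves it, and {\it symmetric} if $\iota$ does.

A hyperbolic closed orbit $\gamma$ has two-dimensional stable and unstable manifolds $W^s(\gamma)$ and $W^u(\gamma)$. Their union is denoted by $W(\gamma)$.

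\begin{defi}
A hyperbolic closed orbit $\gamma$ is {\bf ubiquitous} if it has a transverse homoclinic orbit and if, for every $A\in X$, the fibre $\Sigma^A$ has a point of transverse intersection with $W^s(\gamma)$ and one with $W^u(\gamma)$. We denote by ${\cal G}$ the set of smooth metrics which have a ubiquitous orbit.
\end{defi}

\begin{lemm}\label{lemm:open}
The set ${\cal G}$ is open for the $C^2$ topology.
\end{lemm}
\proo Identify the unit tangent bundles radially. A $C^2$-small change of $g$ is a $C^1$-small change of the vector field, and compact pieces of $W^s(\gamma)$ and $W^u(\gamma)$ vary continuously in the $C^1$ topology. A transverse intersection with $\Sigma^A$ therefore persists for all pairs close to $(g,A)$, and a transverse homoclinic orbit persists too. The compactness of $X$ concludes the proof. \fin

\section{Generic geodesic flows}\label{sec:gen}

We use two assumptions on the metric.

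{\bf (G1) Kupka-Smale condition: no Floquet multiplier of a closed orbit is a root of unity, and the stable and unstable manifolds of hyperbolic closed orbits meet transversally.}

{\bf (G2) Every elliptic closed orbit has arbitrarily small neighbourhoods which are invariant solid tori, the flow on the boundary torus being orbit equivalent to an irrational linear flow.}

By Moser's twist theorem, {\bf (G2)} holds when {\bf (G1)} does and the first Birkhoff invariant of every elliptic orbit is non-zero. Hence the metrics satisfying both assumptions form a residual set for the $C^\infty$ topology \cite[Theorem 2.5]{Co-Pa-02}. Both assumptions pass to the orientation cover of $X$. {\it In sections \ref{sec:gen} to \ref{sec:ubi}, the surface $X$ is orientable and $g$ satisfies {\bf (G1)} and {\bf (G2)}.}

\subsection{Homoclinic orbits and Birkhoff sections}

\begin{theo}[{\cite[Theorem A]{Co-Ol-22}}]\label{theo:CO}
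Every hyperbolic closed orbit $\gamma$ has homoclinic orbits in all the components of $W^s(\gamma)\setminus\gamma$ and of $W^u(\gamma)\setminus\gamma$. Moreover $\ov{W^s(\gamma)}=\ov{W^u(\gamma)}$.
\end{theo}

We write $\beta\sim\gamma$ if $W^u(\beta)$ meets $W^s(\gamma)$ and $W^u(\gamma)$ meets $W^s(\beta)$. By {\bf (G1)} and the inclination lemma, this is an equivalence relation on hyperbolic closed orbits, and $\ov{W(\gamma)}$ depends only on the class of $\gamma$. Each class contains the closed orbits of a horseshoe, so it is infinite.

\begin{theo}[{\cite[Theorem A]{Co-Ma-22}}]
The flow has a Birkhoff section. This is a compact connected immersed surface, whose interior is embedded and transverse to the flow, whose boundary covers finitely many closed orbits, and which meets every orbit segment of some fixed length $T_0$.
\end{theo}

Let $L$ be the union of the boundary orbits and of their flips. It is non-empty by Stokes' formula. Put $N=\Sigma\setminus L$, and let $F$ be the part of the section which lies in $N$. Then $F$ is closed in $N$, and it is a closed orientable surface $\hat F$ minus finitely many punctures. The first return map $f:F\to F$ preserves the area form $d\lambda$, which has finite total mass. It extends to a homeomorphism of $\hat F$. The map
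\[ F\times\R\to N,\qquad (z,t)\mapsto\phi_t(z) \]
is an infinite cyclic covering. A loop whose intersection number with $F$ is $k$ acts on the first factor by $f^{\pm k}$.

\subsection{Thick sets}

\begin{defi}
A non-empty invariant set $Y\subset N$ is {\bf thick} if $Y\cap F$ has finitely many connected components and $f$ permutes them cyclically.
\end{defi}

\begin{lemm}\label{lemm:thick}
The following sets are thick:
\begin{enumerate}
\item $U\setminus L$, where $U$ is a non-empty connected invariant open set;
\item $W^s(\gamma)$ and $W^u(\gamma)$, where $\gamma\not\subset L$ is hyperbolic;
\item $\phi_\R(\Sigma^A\cup O)\setminus L$, where $O$ is a union of small open balls, one around each point of the finite set $\Sigma^A\cap L$.
\end{enumerate}
\end{lemm}
\proo Each of these sets $Y$ is path connected, and its preimage in $F\times\R$ is $(Y\cap F)\times\R$. So $f$ permutes the path components of $Y\cap F$ transitively. They are finite in number as soon as $Y$ contains a loop with non-zero intersection number with $F$.

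In case 2, $\gamma$ is such a loop. If $Y$ has interior points, Poincar\'e recurrence gives an orbit which leaves a small disc of $Y\cap F$ and comes back to it; we close it inside the disc. There remains case 3 with $\Sigma^A\cap L=\emptyset$. By Serre's theorem \cite{Se-51}, there are geodesic loops at $A$ of arbitrarily large length $T$. Closing the corresponding orbit segment by an arc of $\Sigma^A$ gives a loop with intersection number at least $T/T_0-O(1)$. \fin

\begin{lemm}\label{lemm:trap}
Let $C\subset N$ be a closed disc in a surface transverse to the flow. Let $Y$ be a thick set which meets $C$ but not $\partial C$. Then $\ov Y\subset\phi_{[-T,T]}(C)$ for some $T$. If $C\subset F$, then $C$ contains a component of $Y\cap F$.
\end{lemm}
\proo Lift $C$ to $F\times\R$ and project to $F$. We get a continuous map $j:C\to F$ which moves points along their orbits by a bounded time and is open on the interior of $C$. If $C\subset F$, we take the inclusion for $j$. The frontier of the compact set $j(C)$ lies in $j(\partial C)$, which is disjoint from $Y$. So a component of $Y\cap F$ is contained in $j(C)$. The other components are finitely many iterates of this one, and the return time is bounded. Hence $Y$ lies in a compact set $\phi_{[-T,T]}(C)$. \fin

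\section{The behaviour of invariant sets near a closed orbit}

The small rectangles used in this section are a classical tool for area preserving maps; see \cite{Mt-81,Fr-LC-03} and, for flows, \cite{Co-Ol-22}. Thick sets allow us to treat the orbits of $L$ like all the others.

\subsection{The elliptic case}

\begin{lemm}\label{lemm:ell}
Let $\beta$ be an elliptic closed orbit and $E\ne\beta$ a connected invariant set with $\beta\subset\ov E$. Then the boundary of every small enough solid torus given by {\bf (G2)} meets $E$ and is contained in $\ov E$.
\end{lemm}
\proo The set $E$ has points inside and outside the solid torus, so it meets the boundary. Every orbit of the boundary torus is dense in it. \fin

\subsection{The hyperbolic case}

Let $\gamma$ be hyperbolic, $p\in\gamma$, and let ${\cal D}$ be a small transverse disc which meets $L\cup\gamma$ only at $p$. We call {\it axes} the local stable and unstable curves of $p$ in ${\cal D}$. By Theorem \ref{theo:CO} and the inclination lemma, each axis is a $C^1$ limit, from both sides, of curves contained in $W(\gamma)\cap{\cal D}$. These curves form a grid. So $p$ has arbitrarily small closed disc neighbourhoods $Q\subset{\cal D}$ with $\partial Q\subset W(\gamma)$, which we call {\it rectangles}. Moreover, each point of $Q\setminus W(\gamma)$ lies in a {\it cell}, that is, a closed disc $C\subset Q\setminus\{p\}$ with $\partial C\subset W(\gamma)$. Cells are contained in $N$, even if $\gamma\subset L$.

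\begin{lemm}\label{lemm:shield}
Let $Y$ be a thick set disjoint from $W(\gamma)$. Then $\gamma\cap\ov Y=\emptyset$. If $Y$ meets a rectangle $Q$, then $\ov Y\subset\phi_\R(Q)$.
\end{lemm}
\proo If $Y$ does not meet $Q$, it avoids the neighbourhood $\phi_\R(Q)$ of $\gamma$. Otherwise it meets a cell $C$. Lemma \ref{lemm:trap} then gives $\ov Y\subset\phi_{[-T,T]}(C)$, and this set is disjoint from $\gamma$. \fin

\begin{lemm}\label{lemm:class}
Every closed orbit $\beta\subset\ov{W(\gamma)}$ is hyperbolic and satisfies $\beta\sim\gamma$.
\end{lemm}
\proo After changing $\gamma$ within its class, we can assume $\gamma\not\subset L$ and $\gamma\ne\beta$. Both $W^s(\gamma)$ and $W^u(\gamma)$ are thick and contain $\beta$ in their closure. They cannot meet an irrational invariant torus, so $\beta$ is hyperbolic by Lemma \ref{lemm:ell}. By Lemma \ref{lemm:shield}, both of them meet $W(\beta)$. Distinct closed orbits have disjoint stable manifolds and disjoint unstable manifolds. Hence $\beta\sim\gamma$. \fin

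\begin{lemm}\label{lemm:two}
Two invariant open sets which meet $W(\gamma)$ intersect each other.
\end{lemm}
\proo By Theorem \ref{theo:CO}, each of them meets both $W^s(\gamma)$ and $W^u(\gamma)$. By the inclination lemma, the first one contains curves of ${\cal D}$ arbitrarily $C^1$-close to the unstable axis, and the second one contains curves arbitrarily $C^1$-close to the stable axis. Such curves cross. \fin

\subsection{The position of a fibre}

We first show that a fibre cannot touch a stable manifold without crossing it transversally somewhere.

\begin{lemm}\label{lemm:cross}
If $\Sigma^A$ meets $W^s(\beta)$ and $\gamma\sim\beta$, then $\Sigma^A$ has a point of transverse intersection with $W^s(\gamma)$. The same holds for unstable manifolds.
\end{lemm}
\proo We claim that some $v\in\Sigma^A\cap W^s(\beta)$ has no neighbourhood in $\Sigma^A$ contained in the local sheet of $W^s(\beta)$ through $v$. Otherwise $\Sigma^A\cap W^s(\beta)$ is open in $\Sigma^A$. A component $J$ of this set is tangent to $\ker\lambda$, so it runs along a single strong stable curve. This curve is an injectively immersed line, so $J$ is not the whole circle. Both halves of the line contain transverse homoclinic points, so they have infinite length by the inclination lemma. Since $J$ has finite length, its endpoints belong to the line, hence to $W^s(\beta)$. This is a contradiction.

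Take the disc ${\cal D}$ at a point of $\beta$, and push a short arc of $\Sigma^A$ around $v$ into ${\cal D}$ along the flow. We get a smooth arc $c$ which meets the stable axis and is not contained in it. Take a horseshoe containing $\beta$ and homoclinic orbits in all the components of $W^u(\beta)\setminus\beta$. Its stable leaves in ${\cal D}$ accumulate on the stable axis from both sides. On one side, $c$ meets all the leaves close enough to the axis, and these leaves form a family of positive transverse Hausdorff dimension.

We now use the Sard theorem of Buzzi, Crovisier and Sarig \cite[section 4, Theorem 4.2]{B-C-S-22}: the leaves of the stable lamination of a $C^r$ surface horseshoe which are tangent to a given $C^r$ curve have transverse dimension at most $1/r$. Here $r$ is arbitrary, so $c$ crosses some leaf transversally. This leaf is a $C^1$ limit of arcs of $W^s(\beta)$, and hence of arcs of $W^s(\gamma)$. \fin

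\begin{lemm}\label{lemm:Y}
Assume that $\Sigma^A\cap W(\gamma)=\emptyset$. Then there is a connected thick set $Y$, symmetric if $\gamma\sim\iota\gamma$, such that:
\begin{enumerate}
\item $K_A\subset\ov Y$ and $\ov Y\cap W(\gamma)=\emptyset$;
\item for every component $U$ of $\Sigma\setminus\ov Y$, the set $\partial U$ contains no closed orbit, and $\partial U\cap F$ has finitely many components.
\end{enumerate}
\end{lemm}
\proo No point of $\Sigma^A\cap L$ lies in $\ov{W(\gamma)}$. Indeed its orbit $\beta$ would satisfy $\beta\sim\gamma$ by Lemma \ref{lemm:class}, and $\Sigma^A$ would meet $W^s(\gamma)$ by Lemma \ref{lemm:cross}. So we can choose the set $O$ of Lemma \ref{lemm:thick} disjoint from $\ov{W(\gamma)}$, and symmetric if $\gamma\sim\iota\gamma$. The thick set $Y=\phi_\R(\Sigma^A\cup O)\setminus L$ is disjoint from $W(\gamma)$. By Lemma \ref{lemm:shield}, the closed invariant set $\ov Y$ is disjoint from $\gamma$, hence from $W(\gamma)$. It contains $\Sigma^A\cup O$. This proves 1.

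Suppose that a closed orbit $\beta$ lies in $\partial U\subset\ov Y$. If $\beta$ is elliptic, Lemma \ref{lemm:ell} gives a torus which is contained in $\ov Y$ and meets $U$. This is absurd. If $\beta$ is hyperbolic, both $Y$ and $U$ meet $W(\beta)$, by Lemma \ref{lemm:shield}. Then $\Sigma^A\cup O$ meets $W(\beta)$. It therefore contains an arc which crosses $W^s(\beta)$ or $W^u(\beta)$ transversally, by Lemma \ref{lemm:cross} or because $O$ is open. The inclination lemma and Theorem \ref{theo:CO} give $W(\beta)\subset\ov Y$, which is again absurd. In particular, $\partial U$ is a compact subset of $N$.

Let $E\subset\hat F$ be the union of the punctures and of the closure of $Y\cap F$. It is compact and has finitely many components. Hence $H_1(\hat F\setminus E)\simeq\check H^1(\hat F,E)$ is finitely generated. Each component of $\hat F\setminus E$ thus has finitely many ends, and its frontier has finitely many components. By Lemma \ref{lemm:thick}, $U\cap F$ is a finite union of components of $\hat F\setminus E$. Its frontier consists of $\partial U\cap F$ and of isolated punctures. This proves 2. \fin

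\section{A ubiquitous closed geodesic}\label{sec:ubi}

\begin{theo}\label{theo:ubi}
Every metric satisfying {\bf (G1)} and {\bf (G2)} has a ubiquitous closed orbit. On the sphere, there are hyperbolic closed orbits $\gamma$ with $\gamma\sim\iota\gamma$, and all of them are ubiquitous.
\end{theo}

\subsection{Surfaces of positive genus}

Fix a primitive deck transformation $a$ of the universal cover. The shortest closed geodesics in the class of $a$ have $a$-invariant lifts, which are pairwise disjoint minimizing lines. We use two results of Morse \cite{Mo-24} and Hedlund \cite{He-32}; see also \cite{Bi-10} and \cite[Theorem 6.1]{Sc-16}.
\begin{itemize}
\item Two neighbouring lines of this family are joined by heteroclinic geodesics, in both directions.
\item Every point is the origin of a geodesic ray asymptotic to the positive end of a line of the family, and of a ray asymptotic to the negative end of such a line.
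\end{itemize}
By {\bf (G1)}, these closed geodesics are finite in number. They have no conjugate points, so they are hyperbolic. By the first result, they all belong to the class of one of them, $\gamma$. By the second, every fibre meets $W^s(\beta)$ and $W^s(\iota\beta')=\iota W^u(\beta')$ for some $\beta,\beta'\sim\gamma$. Since fibres are symmetric, Lemma \ref{lemm:cross} shows that $\gamma$ is ubiquitous.

\subsection{The sphere: symmetric continua}

In the rest of this section, $X=S^2$. Then $\Sigma=\R P^3$, and $\Sigma/\iota$ is a lens space with fundamental group $\Z/4\Z$. A loop of $\Sigma/\iota$ is a generator if and only if it lifts to a path from some $v$ to $\iota v$. As $\Sigma$ is a rational homology sphere, we have the following facts.
\begin{itemize}
\item If two connected sets, both open or both closed, cover $\Sigma$, then their intersection is connected (Mayer-Vietoris).
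\item For a compact set $K$, Alexander duality gives $\check H^1(K;\Q)\simeq H_1(\Sigma\setminus K;\Q)$. This isomorphism commutes with $\iota$ when $K$ is symmetric.
\end{itemize}
Recall also that if $U$ is a component of the complement of a connected closed set, then $\Sigma\setminus U$ is connected.

\begin{prop}\label{prop:sym}
Let $K$ be a non-empty compact connected set, invariant and symmetric, such that $K\cap F$ has finitely many components. Then $K$ contains a closed orbit.
\end{prop}
\proo Suppose not. Then $K\subset N$. If $Z$ is one of the $m$ components of $K\cap F$, the flow on $K$ is a suspension of $G=f^m:Z\to Z$ with a continuous roof function. The projection of this suspension onto the circle is not homotopic to a constant, so $\check H^1(K;\Q)\ne0$.

We first find a non-zero $\iota$-invariant class in $H_1(\Sigma\setminus K;\Q)$. If no component of $\Sigma\setminus K$ is symmetric, we take $b+\iota b$, where $b\neq0$ is carried by one component. If some component is symmetric, we take in it a path $\alpha$ from $v$ to $\iota v$, and form the $\iota$-invariant cycle $b=\alpha+\iota\alpha$. This loop represents twice a generator of $\Z/4\Z$, so it is not contractible in $\Sigma$. Suppose that a non-zero multiple of $b$ bounds a chain in $\Sigma\setminus K$. This chain avoids a connected symmetric open neighbourhood of $K$, which contains a loop $b'$ of the same kind. The linking number of $b$ and $b'$ is then $0$. But two disjoint non-contractible loops of $\R P^3$ have a linking number in $\frac12+\Z$. So the class of $b$ is not zero.

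By duality, a non-zero class of $\check H^1(K;\Z)$ is $\iota$-invariant. We represent it by a map into $\R/\Z$, and add to this map its composition with $\iota$. We obtain a continuous map
\[ \theta:K\to\R/\Z,\qquad \theta\circ\iota=\theta, \]
which is not homotopic to a constant. Let $\Theta_t(v)\in\R$ be the variation of $\theta$ along $\phi_{[0,t]}(v)$. We have $\Theta_1(\iota\phi_1v)=-\Theta_1(v)$. Averaging an invariant probability measure on $K$ with its flip, we get one for which $\Theta_1$ has mean zero. It corresponds to a $G$-invariant probability measure $\nu$ on $Z$ such that
\begin{equation}\label{equ:zero} \int_Z\delta\,d\nu=0, \end{equation}
where $\delta(z)$ is the variation of $\theta$ along the orbit from $z$ to $G(z)$.

Let $x:Z\to\R/\Z$ be the generator of $\check H^1(Z;\Z)$ given by Lemma \ref{lemm:ann}. Write $\theta_{|Z}=nx+\psi$, with $n\in\Z$ and $\psi$ real and continuous. If $n=0$, then $\delta=\psi\circ G-\psi+k$ for an integer $k$, constant because $Z$ is connected. By (\ref{equ:zero}), $k=0$. Then $\phi_t(z)\mapsto\psi(z)+\Theta_t(z)$ is a real lift of $\theta$ on $K$, which is impossible. So $n\ne0$. Since $\theta\circ G$ is homotopic to $\theta$ on $Z$, we get $x\circ G=x+\rho$ with $\rho$ real and continuous, and
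\[ \delta=n\rho+\psi\circ G-\psi+k,\qquad k\in\Z . \]
By (\ref{equ:zero}), $\int\rho\,d\nu=-k/n$ is rational. This contradicts Lemma \ref{lemm:ann}. \fin

\subsection{The sphere: walls}

\begin{defi}
A {\bf wall} is a closed invariant symmetric set which meets every path joining a vector $v$ to $\iota v$. The last condition means that no component of its complement is symmetric.
\end{defi}

The set $\Sigma$ is a wall. Paths are compact, so the intersection of a chain of walls is a wall. By Zorn's lemma there is a minimal wall, which we fix and denote by $K$. We use its minimality through the next lemma.

\begin{lemm}\label{lemm:exc}
Let $V$ be an invariant open set, and let $U_0$ be either empty or a component of $\Sigma\setminus K$. Assume that every other component which meets $V$ is contained in $V$, and that
\[ V\cap\iota V=V\cap\iota U_0=\emptyset . \]
Then $V\cap K=\emptyset$.
\end{lemm}
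\proo The open sets $V_0=V\cup U_0$ and $\iota V_0$ are disjoint. The complement of $K'=K\setminus(V\cup\iota V)$ is the disjoint union of $V_0$, of $\iota V_0$ and of some components of $\Sigma\setminus K$. None of these open sets contains both a vector and its flip. So $K'$ is a wall, and $K'=K$. \fin

\begin{prop}\label{prop:wall}
There is a hyperbolic closed orbit $\gamma$ with $\gamma\sim\iota\gamma$.
\end{prop}
\proo Suppose that there is none. We show that $K$ contradicts Proposition \ref{prop:sym}.

\medskip\noindent{\it Step 1: $K$ contains no closed orbit.}

Let $\beta$ be elliptic. Let $V$ be the interior of a solid torus given by {\bf (G2)}, so small that $\ov V\cap\iota\ov V=\emptyset$. The flow on $\partial V$ is minimal. So either $\partial V\subset K$, and we put $U_0=\emptyset$, or $\partial V$ lies in a component $U_0$ of $\Sigma\setminus K$. Any other component lies inside $V$ or outside $V$. In the second case, $\iota U_0$ contains $\iota\partial V$, so it lies outside. Lemma \ref{lemm:exc} gives $\beta\cap K=\emptyset$.

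Let $\beta$ be hyperbolic. By Lemma \ref{lemm:two}, at most one component of $\Sigma\setminus K$ meets $W(\beta)$. Call it $U_0$, with $U_0=\emptyset$ if there is none. Then $\iota U_0$ does not meet $W(\beta)$, so its closure is disjoint from $\beta$ by Lemma \ref{lemm:shield}. Since $\beta\not\sim\iota\beta$, Lemma \ref{lemm:class} gives a rectangle $Q_1$ for $\beta$ which is disjoint from $W(\iota\beta)$. Put $V_1=\phi_\R({\rm int}\,Q_1)$. Lemma \ref{lemm:shield}, applied to $\iota\beta$ and $V_1\setminus L$, gives $\iota\beta\cap\ov{V_1}=\emptyset$. We can therefore choose a rectangle $Q\subset Q_1$ disjoint from $\iota V_1\cup\iota U_0$. The set $V=\phi_\R({\rm int}\,Q)$ is disjoint from $\iota V$ and from $\iota U_0$. A component other than $U_0$ which meets $V$ avoids $W(\beta)$, so it lies in $V$ by Lemma \ref{lemm:shield}. Lemma \ref{lemm:exc} gives $\beta\cap K=\emptyset$.

In particular $K\subset N$, and $K\cap F$ is compact.

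\medskip\noindent{\it Step 2: $K$ is connected.}

Suppose that $K$ is the disjoint union of two non-empty closed symmetric sets $K_1$ and $K_2$. They are invariant, and neither is a wall. So each of the open sets $\Omega_i=(\Sigma\setminus K_i)/\iota$ carries the non-zero class of $H_1(\Sigma/\iota;\Z/2\Z)=\Z/2\Z$. These two sets cover $\Sigma/\iota$. By Mayer-Vietoris, $\Omega_1\cap\Omega_2$ carries this class too. This is impossible, since $K$ is a wall.

So $K/\iota$ is connected. If $K$ is not, it is a disjoint union $K_1\cup\iota K_1$, with $K_1$ compact and connected. Let $U$ be the component of $\Sigma\setminus K_1$ which contains $\iota K_1$. The set $\Sigma\setminus U$ is connected, contains $K_1$ and avoids $\iota K_1$, so it lies in $\iota U$. Thus $U$ and $\iota U$ cover $\Sigma$. Their intersection is then non-empty, connected, symmetric and disjoint from $K$. This is again impossible.

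\medskip\noindent{\it Step 3: a closed disc $\Delta\subset F$ whose boundary avoids $K$ is disjoint from $K$.}

Let $U_0$ be the component of $\Sigma\setminus K$ which contains $\partial\Delta$, and let $V=\phi_\R({\rm int}\,\Delta)$. By Lemma \ref{lemm:trap}, every other component which meets $V$ lies in $V$.

The space of orbits in the universal cover of $N$ is the universal cover $\tilde F$ of $F$. It is a plane with the area form $d\lambda$, and the lifts of $\iota$ act on it preserving areas. For an invariant open set $U$, let $a(U)\in\,]0,\infty]$ be the supremum of the areas enclosed by Jordan curves in the preimage of $U\cap F$ in $\tilde F$. Then $a(\iota U_0)=a(U_0)$. Moreover $a(U_0)>{\rm area}(\Delta)$, because $\Delta$ can be slightly enlarged. If $\iota U_0$ met $V$, Lemma \ref{lemm:trap} would place each component of $\iota U_0\cap F$ in an iterate of $\Delta$. We would get $a(\iota U_0)\le{\rm area}(\Delta)$. Hence $V\cap\iota U_0=\emptyset$.

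It follows that the thick set $\iota V$ avoids $U_0$, hence $\partial\Delta$. If it met $V$, Lemma \ref{lemm:trap} would give $\ov{\iota V}\subset V\cup U_0$. But $\ov{\iota V}$ contains $\iota\partial\Delta\subset\iota U_0$, and $\iota U_0$ is disjoint from $V\cup U_0$. Hence $V\cap\iota V=\emptyset$, and Lemma \ref{lemm:exc} applies.

\medskip\noindent{\it Step 4: $K\cap F$ has finitely many components.}

Otherwise $K\cap F$ splits into arbitrarily many disjoint non-empty compact sets. Take the boundaries of disjoint smooth compact neighbourhoods of these sets and erase the superfluous curves. This cuts $F$, along disjoint simple closed curves which avoid $K$, into arbitrarily many pieces, each of which meets $K$. By Step 3, no piece is a closed disc. The Euler characteristics of the pieces are thus non-positive, with sum $\chi(F)$. So the pieces which are not compact annuli have a bounded total number of boundary curves. Hence we can find two compact annular pieces with a common boundary curve $\sigma$.

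In each of these two annuli, $K$ separates the boundary circles; otherwise, cutting along an arc which avoids $K$ would give a disc contradicting Step 3. So the component $P$ of $F\setminus K$ which contains $\sigma$ lies in the union of the two annuli. By Step 3, every simple closed curve of $P$ which bounds a disc in $F$ bounds it in $P$. Therefore $P$ is an open annulus, relatively compact in $F$.

Let $U$ be the component of $\Sigma\setminus K$ which contains $P$. The thick set $U\setminus L$ is relatively compact in $N$, so $U\cap L=\emptyset$. Thus $U$ is the mapping torus of an orientation preserving diffeomorphism of $P$. If this map exchanges the ends of $P$, then $U$ contains an embedded Klein bottle, but $\R P^3$ contains none \cite{Br-Wo-69}. If it does not, then $U$ is the product of a torus by $\R$. So $H_2(U;\Q)\ne0$, and $\Sigma\setminus U$ is disconnected by Alexander duality. This contradicts Step 2.

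\medskip
Steps 1, 2 and 4 together contradict Proposition \ref{prop:sym}. \fin

\subsection{The sphere: end of the proof}

Let $\gamma\sim\iota\gamma$, and suppose that a fibre $\Sigma^A$ does not meet $W(\gamma)$. Let $Y$ be the symmetric set given by Lemma \ref{lemm:Y}. The set $W(\gamma)\cup W(\iota\gamma)$ is connected, symmetric and disjoint from $\ov Y$. So it lies in a symmetric component $U$ of $\Sigma\setminus\ov Y$. The closed connected sets $\ov U$ and $\Sigma\setminus U$ cover $\Sigma$, hence $\partial U$ is non-empty and connected. It is also invariant and symmetric. Part 2 of Lemma \ref{lemm:Y} now contradicts Proposition \ref{prop:sym}.

So every fibre meets $W^s(\gamma)$ or $W^u(\gamma)$. Being symmetric, it also meets $W^u(\iota\gamma)$ in the first case and $W^s(\iota\gamma)$ in the second. By Lemma \ref{lemm:cross}, $\gamma$ is ubiquitous. Theorem \ref{theo:ubi} is proved. \fin

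\section{The main result}

\begin{theo}\label{theo:main}
Let $X$ be a closed connected surface, orientable or not. In the space of smooth metrics, the set ${\cal G}$ is $C^2$-open and $C^\infty$-dense. It contains all the metrics which satisfy {\bf (G1)} and {\bf (G2)}. For each $g\in{\cal G}$, there is $h>0$ with the following properties.
\begin{enumerate}
\item For every non-empty open set $D\subset X$, there is $t_0$ such that
\[ |S_t(A)\cap D|\ge e^{ht}\qquad\mbox{for all }A\in X\mbox{ and all }t\ge t_0 . \]
\item For every $\delta>0$, there is $t_0$ such that, for all $t\ge t_0$ and all $A,B\in X$, at least $e^{ht}$ geodesic arcs with length in $[t-\delta,t+\delta]$ join $A$ to $B$. These arcs can be chosen so that $A$ and $B$ are not conjugate along them.
\item If $g$ satisfies {\bf (G1)} and {\bf (G2)}, then for every $A\in X$
\[ \lim_{t\to+\infty}\frac1t\log|S_t(A)|=\htop(K_A)\ge h, \]
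where $\htop(K_A)$ is the topological entropy of the flow on $K_A=\ov{\phi_\R(\Sigma^A)}$.
\end{enumerate}
\end{theo}

\begin{coro}
For $g\in{\cal G}$, the wave front $S_t(A)$ converges to $X$ in the Hausdorff distance as $t\to+\infty$, uniformly in $A$. In particular, the conjecture of Kang and Knill holds for closed surfaces.
\end{coro}
\noindent{\it Proof of the Corollary.--} Apply part 1 to the balls of a finite covering of $X$ by balls of radius $\varepsilon$. \fin

\section{Proof of Theorem \ref{theo:main}}

Passing to the orientation cover changes neither $|S_t(A)|$ nor $\htop(K_A)$, and a ubiquitous orbit of the cover projects onto a ubiquitous orbit. So the assertions on ${\cal G}$ follow from Lemma \ref{lemm:open} and Theorem \ref{theo:ubi}, and in part 3 we may assume that $X$ is orientable.

\subsection{Parts 1 and 2}

Let $\gamma$ be ubiquitous. It has a transverse homoclinic orbit, so it lies in a basic set $\Lambda$ of positive entropy. Fix $0<h<h'<\htop(\Lambda)$ and $A_0,B_0\in X$. Let $w$ be a point of transverse intersection of $\Sigma^{B_0}$ and $W^u(\gamma)$. Transversality means that the restriction of $\pi_X$ to $W^u(\gamma)$ is a local diffeomorphism at $w$.

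Let $u$ be a short strong unstable arc centred at $w$. After decreasing $\delta$, the map $\pi_X$ embeds $\phi_{[-\delta,\delta]}(u)$ onto a neighbourhood of $B_0$. For every arc $u'$ which is $C^1$-close enough to $u$, it embeds $\phi_{[-\delta,\delta]}(u')$ onto a set containing a fixed neighbourhood $\Omega$ of $B_0$.

By Lemma \ref{lemm:arcs}, for $A$ near $A_0$ and all large $t$, the curve $\phi_t(\Sigma^A)$ contains at least $e^{h't}$ disjoint arcs $u'$ of this kind. For $B\in\Omega$, each of them gives a geodesic from $A$ to $B$, with length in $[t-\delta,t+\delta]$, at which $\exp_A$ is a local diffeomorphism. These geodesics have distinct initial vectors. If $B_0\in D$, each arc also contributes at least a fixed positive amount to $|S_t(A)\cap D|$. The compactness of $X\times X$ makes $t_0$ uniform.

\subsection{Part 3}

By Yomdin's theorem \cite{Yo-87} (see \cite[section 2]{Bu-Pa-97}), the exponential growth rate of the length of a smooth curve under a smooth flow is at most the entropy of any compact invariant set containing it. Hence
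\[ \limsup_{t\to+\infty}\frac1t\log|S_t(A)|\le\htop(K_A), \]
and $\htop(K_A)\ge h$ by part 1. By the variational principle, it is enough to show that the lower limit is at least $h(\mu)$, for every ergodic measure $\mu$ on $K_A$ with entropy $h(\mu)>0$.

Let $0<\eta<h(\mu)$, and take $\Lambda$, $\beta$ and $z$ as in Lemma \ref{lemm:katok}. We claim that $\Sigma^A$ meets $W(\beta)$. If not, take $Y$ as in Lemma \ref{lemm:Y}. We have $z\in K_A\subset\ov Y$, so $Y$ meets the arbitrarily small discs around $z$ whose boundaries lie in $W(\beta)$. By Lemma \ref{lemm:trap}, each of these discs contains one of the finitely many components of $Y\cap F$. So one component is $\{z\}$, and $Y$ is a closed orbit. This is absurd, since $\Sigma^A\subset\ov Y$.

Replacing $(\Lambda,\beta)$ by $(\iota\Lambda,\iota\beta)$ if necessary, which does not change the entropy, we can assume that $\Sigma^A$ meets $W^s(\beta)$. By Lemma \ref{lemm:cross}, it does so transversally at some point. The zeros of a non-trivial Jacobi field are isolated, so some strong unstable arc $u\subset W^u(\beta)$ is immersed by $\pi_X$. Lemma \ref{lemm:arcs}, applied to $u$, gives
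\[ \liminf_{t\to+\infty}\frac1t\log|S_t(A)|\ge\htop(\Lambda)>h(\mu)-\eta . \]
We let $\eta$ tend to $0$. \fin

\section{Examples}

\subsection{Ellipsoids}
On an ellipsoid with three distinct axes, the geodesics through the umbilics cover the surface and are asymptotic to the middle principal ellipse. Its stable and unstable manifolds form connections between its two orientations, so {\bf (G1)} fails. The growth of $|S_t(A)|$ is at most linear \cite{CdV-21}. The orbit $\gamma$ of Theorem \ref{theo:ubi} plays the role of this ellipse on a generic sphere, with split separatrices.

\subsection{The spheres of Burns and Paternain}
Every ergodic measure is supported in some $K_A$, so $\sup_A\htop(K_A)$ is the topological entropy of the flow. For the open set of metrics built in \cite[section 4]{Bu-Pa-97} and for $A$ near a pole, $K_A$ lies in an invariant set of smaller entropy. So the limit in part 3 does depend on the source for some generic metrics.

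\subsection{Katok's Finsler spheres}
The geodesic flow of Katok's non-reversible metrics \cite{Ka-73} is the round flow composed with a rotation flow. For an irrational parameter, it has two closed orbits, both elliptic, and it satisfies {\bf (G1)} and {\bf (G2)}. Its wave fronts are round circles, so their lengths are bounded. The symmetry $\iota$ is therefore essential in Theorem \ref{theo:ubi}.

\begin{appendix}

\section{Arcs near a basic set}

A {\it basic set} is a compact, transitive, locally maximal hyperbolic set. The next lemma combines standard arguments and holds for every smooth metric.

\begin{lemm}\label{lemm:arcs}
Let $\Lambda$ be a basic set, $\gamma\subset\Lambda$ a closed orbit and $0<h<\htop(\Lambda)$. Assume that $\Sigma^{A_0}$ has a point of transverse intersection with $W^s(\gamma)$. Let $u\subset W^u(\gamma)$ be a compact strong unstable arc and $\varepsilon>0$. There are $t_0$ and a neighbourhood of $A_0$ such that, for $t\ge t_0$ and $A$ in this neighbourhood, $\phi_t(\Sigma^A)$ contains at least $e^{ht}$ disjoint arcs which are $\varepsilon$-close to $u$ in the $C^1$ topology.
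\end{lemm}
\proo By Bowen \cite[section 3]{Bo-72}, either the flow on $\Lambda$ is a suspension with constant roof $c$, or it has the specification property. We exclude the first case. There we would have a continuous map $\chi:\Lambda\to\R/c\Z$ with $\chi\circ\phi_t=\chi+t$. Such a map is constant on strong stable and strong unstable sets. Since $\Lambda$ is not a single orbit, it has arbitrarily small non-degenerate quadrilaterals, with vertices in $\Lambda$ and strong stable or unstable sides, closed up by an orbit segment of some duration $\tau$. The existence of $\chi$ gives $\tau\in c\Z$. But the sides are tangent to $\ker\lambda$. So, by Stokes' formula, $|\tau|$ is the $d\lambda$-area of the quadrilateral projected onto a transverse disc. This area is small and non-zero, a contradiction.

Fix $p\in\gamma$ and $h<h'<\htop(\Lambda)$. Choose $\eta>0$ such that, for all large $s$, $\Lambda$ has an $(s,\eta)$-separated set with at least $e^{h's}$ points. Fix $r$ small compared with $\eta$, and let $u_z$ be the strong unstable arc of radius $r$ centred at $z\in\Lambda$. The arc $u$ is contained in the image of $u_p$ at some fixed time, so it is enough to treat $u=u_p$.

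Let $\delta$ be much smaller than $r$ and $\varepsilon$. By the inclination lemma, there is $t_1$ such that, for all $A$ near $A_0$, $\phi_{t_1}(\Sigma^A)$ contains an arc $\sigma$ which is $\delta$-close to $u_p$. By specification, there are $T$ and, for every large $s$, an $(s,\eta/2)$-separated set of at least $e^{h'(s-2T)}$ points $z\in\Lambda$ such that $z$ and $\phi_s(z)$ are $\delta$-close to $p$.

For each such $z$, the arc $\sigma$ is $C^1$-close to $u_z$. The graph transform along the orbit of $z$ increases the $C^1$ distance to the strong unstable arcs at most by a factor independent of time. So $\sigma$ has a subarc $\sigma_z$ which stays within $O(r)$ of the orbit of $z$ during $[0,s]$, and such that $\phi_s(\sigma_z)$ is close to $u_{\phi_s(z)}$. For $\delta$ small enough, this image is $\varepsilon$-close to $u_p$. The arcs $\sigma_z$ are disjoint, because the points $z$ are separated. We take $s=t-t_1$. \fin

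\section{Annular continua}\label{app:ann}

A compact connected subset of a surface is {\it annular} if it is a decreasing intersection of closed annuli, each of them essential in the interior of the previous one. We use two theorems.
\begin{itemize}
\item (Koropecki \cite{Ko-10}.) Consider a homeomorphism without wandering points of a closed orientable surface. An invariant compact connected set without periodic points is annular, or is the whole surface.
\item (Franks and Le Calvez \cite[Proposition 5.4]{Fr-LC-03}.) Consider an area preserving homeomorphism of the annulus, isotopic to the identity, and an invariant essential annular set $Z$. Every rational number in the rotation interval of $Z$ is realized by a periodic point in $Z$. This interval is the set of mean rotation numbers of the invariant probability measures on $Z$.
\end{itemize}

\begin{lemm}\label{lemm:ann}
Let $G=f^m$ with $m\ge1$, and let $Z\subset F$ be a non-empty compact connected $G$-invariant set without periodic points. Then $\check H^1(Z;\Z)$ is infinite cyclic, generated by a map $x:Z\to\R/\Z$. If $x\circ G=x+\rho$ with $\rho$ real and continuous, then $\int\rho\,d\nu$ is irrational for every $G$-invariant probability measure $\nu$ on $Z$.
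\end{lemm}
\proo The map $G$ preserves a finite measure of full support on $\hat F$. So $Z$ is annular, by the first theorem. Choose smooth closed annuli ${\cal A}_0\subset{\rm int}\,{\cal A}_1\subset F$, which are neighbourhoods of $Z$ in which $Z$ is essential, with $G({\cal A}_0)\subset{\rm int}\,{\cal A}_1$. We take for $x$ the angular coordinate of ${\cal A}_1$.

If $x\circ G=x+\rho$, then $G$ preserves the orientation of the core. It also preserves that of $F$, hence each side of $Z$. On each side, the parts of ${\cal A}_1\setminus{\cal A}_0$ and of ${\cal A}_1\setminus G({\cal A}_0)$ are annuli of the same area, because $G$ preserves the area and $Z$. By the Oxtoby-Ulam theorem, $G_{|{\cal A}_0}$ extends to an area preserving homeomorphism of ${\cal A}_1$ isotopic to the identity. The number $\int\rho\,d\nu$ is the mean rotation number of $\nu$ for one of its lifts. It is irrational by the second theorem. \fin

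\section{Measures of positive entropy}

An ergodic measure $\mu$ of positive entropy is hyperbolic, by Ruelle's inequality. We use two facts from Pesin theory for flows in dimension three.
\begin{itemize}
\item (Katok's horseshoe theorem \cite{Ka-80}; for flows, see \cite{Li-Yo-12} and \cite[section 10]{B-C-L-23}.) For each $\eta>0$, there is a basic set $\Lambda$ with $\htop(\Lambda)>h(\mu)-\eta$ which is homoclinically related to $\mu$. This means that, for a closed orbit $\beta\subset\Lambda$ and $\mu$-almost every $v$, the stable and unstable manifolds of the orbit of $v$ have points of transverse intersection with $W^u(\beta)$ and $W^s(\beta)$ respectively.
\item (Inclination lemma \cite[section 10]{B-C-L-23}.) In this situation, for $\mu$-almost every $v$, compact discs in the stable (resp.\ unstable) manifold of the orbit of $v$ are $C^1$ limits of discs of $W^s(\beta)$ (resp.\ $W^u(\beta)$).
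\end{itemize}
The next lemma is the construction of $su$-quadrilaterals of \cite{B-C-S-22}, carried out in the section $F$.

\begin{lemm}\label{lemm:katok}
With $\mu$, $\Lambda$ and $\beta$ as above, some point $z\in F\cap{\rm supp}\,\mu$ has arbitrarily small closed disc neighbourhoods in $F$ whose boundaries lie in $W(\beta)$.
\end{lemm}
\proo We have $\mu(L)=0$, so $\mu$ induces an $f$-invariant measure on $F$. Take a compact set $E\subset F\cap{\rm supp}\,\mu$, of positive measure and small diameter, made of points to which the two facts apply. We can require that the traces on $F$ of their local stable and unstable manifolds are transverse curves of uniform size, which vary continuously in the $C^1$ topology. These curves form two families of graphs, and each family is linearly ordered.

Each curve has measure zero, since $\mu$ is not carried by a closed orbit. In each family, only countably many curves are isolated from one side. So, for almost every $z\in E$, both curves through $z$ are accumulated from both sides. Hence $z$ lies inside arbitrarily small quadrilaterals bounded by curves of the two families. By the inclination lemma, the four sides can be replaced by nearby arcs of $W(\beta)\cap F$. \fin

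\end{appendix}

\end{document}
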